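# Large-data global well-posedness for the three-dimensional irrotational Euler–plate system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a three-dimensional irrotational ideal fluid of infinite depth beneath a linear elastic plate with inertia. There is no viscosity and no damping. We prove that the problem is globally well posed for arbitrary data in the energy space $H^2(\mathbb R^2)\times L^2(\mathbb R^2)$, and that all higher Sobolev regularity propagates. In particular, smooth solutions of any size never form a singularity. This was previously known only for a two-dimensional fluid.

## 1. Introduction

The fluid occupies $\Omega(t)=\{(x,z)\in\mathbb R^2\times\mathbb R: z<\eta(t,x)\}$. With the physical constants set to one, its velocity potential $\phi$ and pressure $\mathsf P$ satisfy
$$
\begin{aligned}
&\Delta_{x,z}\phi=0, && \phi_t+\tfrac12|\nabla_{x,z}\phi|^2+z+\mathsf P=0 &&\text{in }\Omega(t),\\
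&\eta_t=\phi_z-\nabla\eta\cdot\nabla\phi, && \eta_{tt}+\Delta^2\eta=\mathsf P &&\text{on }z=\eta .
\end{aligned}\tag{1.1}
$$
Let $\psi=\phi|_{z=\eta}$, let $h=G(\eta)\psi=(\phi_z-\nabla\eta\cdot\nabla\phi)|_{z=\eta}$, and let $R(\eta)=(1+G(\eta))^{-1}$. In terms of $u=\psi+h$, the system becomes (see [AKT, ASY])
$$
\eta_t=u-\psi,\qquad u_t=-(1+\Delta^2)\eta-N,\qquad \psi=R(\eta)u,\tag{1.2}
$$
where
$$
N=\frac12|\nabla\psi|^2-\frac{(h+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)} .
$$
Its energy is $E=\frac12\big(\|\eta\|_2^2+\|\Delta\eta\|_2^2+\langle(1-R(\eta))u,u\rangle\big)$.

### Previous results

For a two-dimensional fluid there are three global results.

- Alazard, Kukavica and Tuffaha [AKT] constructed global periodic weak solutions. They note that their argument falls just short in three dimensions, where it would require replacing $\Delta^2$ by $\Delta^{2+\epsilon}$.
- Alazard, Shao and Yang [ASY] proved global well-posedness in $H^2(\mathbb R)\times L^2(\mathbb R)$, with a continuous flow and propagation of regularity.
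- Wang and Yang [WY] proved global well-posedness for a structurally damped beam, allowing finite-energy potentials that are not in $L^2$.

For a three-dimensional fluid the known results are local in time. Kukavica and Tuffaha [KT], and Aydın, Kukavica and Tuffaha [AyKT], treat a periodic channel and allow vorticity. In [AyKT] the velocity is in $H^{5/2+\delta}$ and the displacement is in $H^{4+\delta}$. Weakly nonlinear models of a related damped system are studied in [AGZ]. To our knowledge, global existence for (1.1) was open even for weak solutions. For ordinary water waves, the global regularity theorems require small data; see [IP].

### The result

Write $U=(\eta,u)$ and $B^s_q=B^s_{q,2}(\mathbb R^2)$, and set
$$
\mathcal H^s=H^{s+2}\times H^s,\qquad \mathcal W=\mathcal H^0\cap(B^2_4\times B^0_4).
$$
For $j=1,2$, let $L^q_jL^r$ denote $L^q_{x_j}L^r_{t,x_{3-j}}$. A *solution* is a distributional solution of (1.2) that satisfies, on every compact time interval $I$,
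$$
U\in C(I;\mathcal H^0)\cap L^4(I;\mathcal W),\qquad \nabla\eta\in L^q_jL^\infty\quad(j=1,2,\ 2\le q<\infty).\tag{1.3}
$$
At almost every time $\eta$ is then Lipschitz, and Section 3 shows that $\psi\in H^1$. So every term of (1.2) is defined.

**Theorem.** *Let $s\ge0$ and $U_0\in\mathcal H^s$.*

1. *There is a unique solution on $\mathbb R$ with $U(0)=U_0$. It belongs to $C(\mathbb R;\mathcal H^s)$, conserves $E$, and satisfies*
$$
\|U(t)\|_{\mathcal H^s}\le Ce^{C|t|}(1+\|U_0\|_{\mathcal H^s}),\tag{1.4}
$$
*where $C$ depends only on $s$ and on a bound for $\|U_0\|_{\mathcal H^0}$.*
2. *For compact $I$, the map $U_0\mapsto U$ is continuous from $\mathcal H^s$ to $C(I;\mathcal H^s)$. For $s=0$ it is Lipschitz on bounded sets.*
3. *If $s\ge2$, uniqueness holds in $C(I;\mathcal H^s)$ without assuming (1.3).*

*In particular, any $\eta_0,\psi_0\in H^\infty(\mathbb R^2)$ generate a global smooth solution of (1.1).*

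We do not treat vorticity or periodic boundary conditions.

### Method

We start from the idea used in [WY], which builds on [ASY]. The resolvent and the Rellich identity turn the fluid into a forcing term for the flat plate equation. One symmetrizes at high frequency and sets aside the low frequencies of $u$, so that the lifespan depends only on the energy.

Two new obstacles arise in three dimensions.

First, the energy does not bound the slope $\nabla\eta$. We prove elliptic estimates that depend polynomially on the slope. This costs only an arbitrarily small power of a Strichartz norm.

Second, the principal symbol of $G(\eta)$ is no longer $|\xi|$, so the forcing loses a derivative. However, the symbol differs from $|\xi|$ only *quadratically* in the slope. We show that on short time intervals the energy controls $|\nabla\eta|^2$ in $L^1_jL^\infty$. Local smoothing then recovers the derivative.

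Several tools come from elsewhere. The pairing of local smoothing with a maximal estimate is due to Kenig, Ponce and Vega [KPV]; see also [IK]. We also use a positive commutator in the spirit of Doi [D], the spaces of bounded 2-variation of [KoT, HHK], and the Bona–Smith argument [BS]. Proposition 3 is a low-regularity form of the paralinearization of Alazard and Métivier [AM].

## 2. Preliminaries

Fix a radial $\chi\in C_c^\infty(\{|\xi|<2\})$ with $0\le\chi\le1$ and $\chi=1$ on the unit ball. Put $S_\rho=\chi(D/\rho)$. For dyadic $\lambda\ge1$, set
$$
P_1=S_1,\qquad P_\lambda=S_\lambda-S_{\lambda/2}\ \ (\lambda\ge2),\qquad P_\lambda^+=S_{8\lambda}-S_{\lambda/16}.
$$
We write $g_\lambda=P_\lambda g$ and $g^\sharp=(1-S_1)g$. When $\lambda$ is fixed, we write $a^{\rm lo}=S_{\lambda/100}a$ and $a^{\rm hi}=a-a^{\rm lo}$. We use Bernstein's inequalities and the standard product and composition estimates [BCD, Ch. 2]. Convolution with an $L^1$ kernel is bounded on every mixed norm below.

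Put $p=\nabla\eta$, $f=(h,\nabla\psi)$ and $v=\nabla_{x,z}\phi|_{z=\eta}$. Then
$$
v_3=\frac{h+p\cdot\nabla\psi}{1+|p|^2},\qquad (v_1,v_2)=\nabla\psi-v_3p,\qquad 2N=|v|^2-2v_3h .
$$

For Lipschitz $\eta$ and $u\in L^2$, the resolvent is defined variationally. The function $\Phi(x,z)=\phi(x,z+\eta(x))$ is the unique solution of
$$
\int_{z<0}\begin{pmatrix}I&-p\\-p^{\mathsf T}&1+|p|^2\end{pmatrix}\nabla_{x,z}\Phi\cdot\nabla_{x,z}\Psi+\int_{z=0}\Phi\Psi=\int_{z=0}u\Psi\qquad\text{for all }\Psi,\tag{2.1}
$$
among functions whose gradient and trace are square integrable. Its trace is $\psi=R(\eta)u$.

Call $U$ *smooth* if $\eta,u\in H^\infty$. In that case, differentiating (2.1) shows that $\psi$ and $\nabla_{x,z}\Phi$ lie in $H^\infty$ and depend smoothly on $U$. The classical shape derivative formula [L] reads
$$
DG(\eta)[\dot\eta]\psi=-G(\eta)(\dot\eta v_3)-\operatorname{div}(\dot\eta\,(v_1,v_2)).
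$$
It gives
$$
\langle DR(\eta)[\dot\eta]u,u\rangle=-2\int\dot\eta\,N\,dx.\tag{2.2}
$$

**Lemma 1.** *For smooth functions:*

(a) $\|v\|_2\le2\|h\|_2\le2\|u\|_2$ *and* $\|N\|_1\le4\|h\|_2^2$;

(b) $\|R(\eta)-R(\tilde\eta)\|_{L^2\to L^2}\le8\|\eta-\tilde\eta\|_\infty$;

(c) $\|DR(\eta)[\dot\eta]u\|_{H^{1/2}}\le C(1+\|p\|_\infty)^C\|\nabla\dot\eta\|_\infty\|u\|_2$;

(d) $\|\psi^\sharp\|_2^2\le C(1+\|\eta\|_\infty)\langle\psi,h\rangle$.

*Proof.* Since $\langle\psi,h\rangle=\|\nabla_{x,z}\phi\|_2^2\ge0$, we have $\|\psi\|_2^2+\|h\|_2^2\le\|u\|_2^2$. The field $2\phi_z\nabla_{x,z}\phi-|\nabla_{x,z}\phi|^2e_3$ is divergence free. Integrating its divergence gives the Rellich identity $\|v\|_2^2=2\int v_3h$ (compare [AA]). This proves (a).

Part (b) follows from (a), (2.2) and self-adjointness. For (c), differentiate (2.1) in $\eta$, test with $\dot\Phi$, and use the trace theorem.

For (d), let $H=1+\|\eta\|_\infty$. Vertical integration gives $\|\psi-\phi(\cdot,-H)\|_2^2\le2H\|\phi_z\|_2^2$. The trace theorem in $\{z<-H\}$ bounds $\|\phi(\cdot,-H)\|_{\dot H^{1/2}}$ by $\|\nabla_{x,z}\phi\|_2$. ∎

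By (b), $R$ and $E$ extend continuously to all $\eta\in H^2$. The extension agrees with (2.1) on $\mathcal W$, where smooth approximations of $\eta$ converge in $W^{1,\infty}$.

## 3. The resolvent at a fixed time

Constants in $\lesssim$ may depend on $s$ and on an energy-level bound $M$. Given a number $X\ge1$, we write
$$
a\lessapprox b\quad\text{if}\quad a\le C_{\epsilon,s,M}X^\epsilon b\ \text{ for every }\epsilon>0 .
$$
Suppose $\|\eta\|_{H^2}\le M$ and $X\ge1+\|\eta\|_{B^2_4}$. Then $\|p_\mu\|_\infty\lesssim\min(1,\mu^{-1/2}X)$, and hence
$$
\|p\|_{C^\epsilon}\le C_{\epsilon,M}X^{2\epsilon}\quad(0<\epsilon<\tfrac12).\tag{3.1}
$$
Thus **every fixed power of $1+\|p\|_\infty$ is $\lessapprox1$.** Also $\|\nabla p\|_4\lesssim X$, because $B^0_4\subset L^4$.

Call a smooth function *tempered* if it and each of its derivatives grow at most polynomially. A tempered function of $(\omega,p)$, with $\omega\in S^1$, has a Fourier series in $\omega$ with coefficients $b_\ell(p)$. For every $k$, the functions $\ell^kb_\ell$ are tempered uniformly in $\ell$. Our estimates lose only powers of $\ell$, so these series can always be summed.

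### 3.1 Freezing the coefficients

In this subsection $\eta$ may take values in $\mathbb R^d$. Let $k(y,z)$ be odd and homogeneous of degree $-2$ on $(\mathbb R^2\setminus0)\times\mathbb R^d$, with tempered restriction to $|y|=1$. Define
$$
\begin{aligned}
\mathcal Tg(x)&={\rm p.v.}\int k\big(y,\eta(x)-\eta(x-y)\big)g(x-y)\,dy,\\
\mathcal T^0g(x)&={\rm p.v.}\int k\big(y,p(x)\cdot y\big)g(x-y)\,dy .
\end{aligned}
$$
Expanding in $\omega=y/|y|$ gives $\mathcal T^0=\sum b_\ell(p)M_\ell$. Here the $M_\ell$ are convolution singular integrals with smooth, odd, homogeneous kernels.

**Lemma 2.** *Let $\eta,g\in H^\infty$, $\|\eta\|_{H^2}\le M$, $X\ge1+\|\eta\|_{B^2_4}$ and $s\ge0$. Let $b$ be tempered, and let $m$ be smooth and homogeneous of degree zero. For $\lambda\ge2$, let $\mathcal E_\lambda$ be one of the operators*
$$
[P_\lambda m(D),b(p)],\qquad b(p)^{\rm hi}P_\lambda,\qquad P_\lambda(\mathcal T-\mathcal T^0).
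$$
*Then*
$$
\|\lambda^{1+s}\mathcal E_\lambda g\|_{\ell^2L^{4/3}}\lessapprox X\|g\|_{H^s}+\|\eta\|_{B^{s+2}_4}\|g\|_2 .
$$

*Proof.* Fix an integer $\nu>s+2$ and put
$$
\kappa_\lambda=\lambda\sum_\mu\min\{(\mu/\lambda)^{3/2},(\mu/\lambda)^\nu\}\|\eta_\mu\|_4 .
$$
Young's inequality gives $\|\lambda^{1+s}\kappa_\lambda\|_{\ell^2}\lesssim\|\eta\|_{B_4^{s+2}}$. So it suffices to prove
$$
\|\mathcal E_\lambda g\|_{4/3}\lessapprox\lambda^{-1}X\|P_\lambda^+g\|_2+\kappa_\lambda\|g\|_2.\tag{3.2}
$$

Introduce the seminorm $[a]_\lambda=\inf_{a'}(\|a-a'\|_4+\lambda^{-\nu}\|\nabla^\nu a'\|_4)$. The choice $a'=S_\lambda a$ is optimal up to a constant, and
$$
\|a^{\rm hi}\|_4\lesssim[a]_\lambda\lesssim\sum_\mu\min(1,\mu/\lambda)^\nu\|a_\mu\|_4 .
$$
Applying the Gagliardo–Nirenberg–Moser inequalities to the smoothed functions gives
$$
\begin{aligned}
[a_1a_2]_\lambda&\lesssim\|a_1\|_\infty[a_2]_\lambda+\|a_2\|_\infty[a_1]_\lambda,\\
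[b(a)]_\lambda&\lesssim(1+\|a\|_\infty)^C[a]_\lambda .
\end{aligned}\tag{3.3}
$$
We have $\lambda[\eta]_\lambda+[p]_\lambda\lesssim\kappa_\lambda$, so $\|b(p)^{\rm hi}\|_4\lessapprox\kappa_\lambda$.

This proves (3.2) for the second operator, and for the contribution of $b(p)^{\rm hi}$ to the first. The commutator with $b(p)^{\rm lo}$ acts only on $P_\lambda^+g$. Its kernel representation bounds it by $C\lambda^{-1}\|\nabla(b(p))\|_4\|P^+_\lambda g\|_2$, as required.

For the third operator, write $(\mathcal T-\mathcal T^0)g(x)=\int K_y(x)g(x-y)\,dy$, where
$$
K_y=\zeta_y\cdot\int_0^1\partial_zk(y,p\cdot y+\theta\zeta_y)\,d\theta,\qquad \zeta_y(x)=\eta(x)-\eta(x-y)-p(x)\cdot y .
$$
Split $K_y=K_y^{\rm lo}+K_y^{\rm hi}$ in the variable $x$. To justify the manipulations below, insert a cutoff $\chi(y/\rho)$ and let $\rho\to\infty$. All bounds are uniform in $\rho$.

*The part $K^{\rm lo}_y$.* We may replace $g$ by $g^+=P_\lambda^+g$. Since $\nabla_y\zeta_y=p(x-y)-p(x)$, we have
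$$
\|\nabla_y^i\zeta_y\|_4\lesssim|y|^{2-i}X\quad(i\le2),\qquad \|\nabla^i_y\zeta_y\|_\infty\lessapprox|y|^{1-i}\quad(i\le1).
$$
In each term of $\nabla_y^iK_y$, place the most differentiated factor $\zeta_y$ in $L^4$ and the others in $L^\infty$. This gives
$$
\|\nabla_y^iK_y\|_4\lessapprox|y|^{-1-i}X\qquad(i\le2),
$$
and the same bound holds for $K_y^{\rm lo}$. In the region cut off by $\chi(\lambda y)$, use it with $i=0$. In the complementary region, write $g^+=\Delta\Delta^{-1}g^+$ and integrate by parts twice in $y$. The total is
$$
\lessapprox X\|g^+\|_2\Big(\int_{|y|\le2/\lambda}\frac{dy}{|y|}+\lambda^{-2}\int_{|y|\ge1/\lambda}\frac{dy}{|y|^3}\Big)\lesssim\lambda^{-1}X\|g^+\|_2 .
$$

*The part $\chi(\lambda y)K_y^{\rm hi}$.* Put $e_y=\zeta_y/|y|$. Then $\|P_\mu e_y\|_4\lesssim\min(1,\mu|y|)\,\mu\|\eta_\mu\|_4$, so $[e_y]_\lambda\lesssim(\lambda|y|)^{1/2}\kappa_\lambda$. By homogeneity,
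$$
|y|^2K_y=e_y\cdot\int_0^1\partial_zk(\omega,p\cdot\omega+\theta e_y)\,d\theta .
$$
For $|y|\le2/\lambda$, (3.3) therefore gives
$$
\|K_y^{\rm hi}\|_4\lessapprox|y|^{-2}\big((\lambda|y|)^{1/2}+\|e_y\|_\infty\big)\kappa_\lambda .
$$
By (3.1), $\|e_y\|_\infty\le C_\epsilon X^{2\epsilon}|y|^\epsilon$. Integrating in $y$ gives a contribution $\lessapprox\kappa_\lambda\|g\|_2$.

*The part $(1-\chi(\lambda y))K_y^{\rm hi}$.* We estimate the two kernels separately. The kernel of $\mathcal T$ is $|y|^{-2}k(\omega,\sigma_y)$, with $\sigma_y=(\eta-\eta(\cdot-y))/|y|$. Here $[\sigma_y]_\lambda\lesssim(\lambda|y|)^{-1}\kappa_\lambda$. By (3.3), its contribution is
$$
\lessapprox\kappa_\lambda\|g\|_2\int_{|y|\ge1/\lambda}\lambda^{-1}|y|^{-3}dy\lesssim\kappa_\lambda\|g\|_2 .
$$
The contribution of $\mathcal T^0$ is $\sum b_\ell(p)^{\rm hi}M_{\ell,\lambda}g$, where $M_{\ell,\lambda}$ is a smooth truncation of $M_\ell$. These truncations are bounded on $L^2$ uniformly in $\lambda$. So this contribution is also $\lessapprox\kappa_\lambda\|g\|_2$. ∎

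### 3.2 Paralinearization

With $p^\perp=(-p_2,p_1)$ and $\omega=(\cos\theta,\sin\theta)$, expand
$$
\big(1+(p^\perp\cdot\omega)^2\big)^{-1/2}=\sum_{\ell\ge0}c_\ell(p)Y_\ell(\omega).
$$
Here $c_0=Y_0=1$, and $(Y_\ell)_{\ell\ge1}$ is the list $1,\cos2\theta,\sin2\theta,\cos4\theta,\dots$. The left side is $1+O(|p|^2)$, so for some $q_0\ge2$,
$$
|c_\ell(p)|+|p||\nabla c_\ell(p)|\le C\ell^{-20}(|p|^2+|p|^{q_0})\qquad(\ell\ge1).\tag{3.4}
$$
For $\lambda\ge2$, set $a_\ell=c_\ell(p)^{\rm lo}$ and $\mathsf R_\ell=Y_\ell(D/|D|)\nabla|D|^{-1}$. Define the remainder $r_\lambda$ by
$$
\nabla\psi_\lambda=\sum_{\ell\ge0}a_\ell\,\mathsf R_\ell h_\lambda+r_\lambda.\tag{3.5}
$$
Its spectrum lies in $|\xi|\le3\lambda$. From now on,
$$
\begin{aligned}
X&=1+\|\eta\|_{B^2_4}+\|u^\sharp\|_{B_4^0},\\
X_s&=\|\eta\|_{B_4^{s+2}}+\|u^\sharp\|_{B^s_4}+X\big(1+\|\eta\|_{H^{s+2}}+\|u^\sharp\|_{H^s}\big).
\end{aligned}
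$$

**Proposition 3.** *Let $U$ be smooth, with $\|\eta\|_{H^2}+\|u^\sharp\|_2+\|h\|_2\le M$. Then $\|f\|_2\lessapprox1$ and $\|f\|_4\lessapprox X$. For every $s\ge0$,*
$$
X\|f\|_{H^s}+\|\lambda^{1+s}r_\lambda\|_{\ell^2L^{4/3}}+\|N\|_{B^s_{4/3}}\lessapprox X_s .
$$

*Proof.* Lemma 1(a) gives $\|f\|_2\lessapprox1$.

*Step 1: the structure of $r_\lambda$.* We claim that each component of $r_\lambda$ is a rapidly convergent sum of terms
$$
b'(p)\,\mathcal E_\lambda\,m'(D)\big(b''(p)f_i\big).\tag{3.6}
$$
Here $b',b''$ are tempered, $m'$ is smooth and homogeneous of degree zero, $f_i$ is a component of $f$, and $\mathcal E_\lambda$ is as in Lemma 2. Write $\equiv$ for equality modulo such sums.

Let $\tau_j=(e_j,p_j)$ and $\mathbf n=\tau_1\times\tau_2=(-p,1)$. Then
$$
\tau_j\cdot v=\partial_j\psi,\qquad \mathbf n\cdot v=h,\qquad \mathbf n\times v=\partial_1\psi\,\tau_2-\partial_2\psi\,\tau_1 .
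$$
The field $1_\Omega\nabla_{x,z}\phi$ lies in $L^2(\mathbb R^3)$. Its divergence and curl are measures on the surface, with densities $-h$ and $-\mathbf n\times v$ with respect to $dx$. Let $\Gamma=1/(4\pi|\cdot|)$ on $\mathbb R^3$, and let $\mathcal T$ be the vector operator with kernel $k=\nabla\Gamma$. Helmholtz's formula, averaged over the two sides of the surface, gives
$$
\tfrac12v=\mathcal Th-\mathcal T\times(\partial_1\psi\,\tau_2-\partial_2\psi\,\tau_1).
$$

Since $v$ is a tempered matrix function of $p$ applied to $f$, we have $\partial_j\psi_\lambda\equiv\tau_j\cdot P_\lambda v$. Insert the formula for $v$, replace $\mathcal T$ by $\mathcal T^0$, and use the identity
$$
P_\lambda b_\ell M_\ell b''=[P_\lambda,b_\ell]M_\ell b''+b_\ell[P_\lambda M_\ell,b'']+b''b_\ell M_\ell P_\lambda .
$$
We obtain
$$
\partial_j\psi_\lambda\equiv2\tau_j\cdot\Big(\mathcal T^0h_\lambda-(\mathcal T^0\partial_1\psi_\lambda)\times\tau_2+(\mathcal T^0\partial_2\psi_\lambda)\times\tau_1\Big).
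$$
The kernel of $\mathcal T^0$ is parallel to $(y,p\cdot y)$, which is tangent to the surface at $x$. Both cross products are therefore normal, and they drop out.

The operator $2\tau_j\cdot\mathcal T^0$ has kernel $\partial_{y_j}[2\Gamma(y,p\cdot y)]$. The Fourier transform of $1/(2\pi|y|)$ is $1/|\xi|$. A linear change of variables shows that the symbol of this operator is
$$
i\xi_j\big(|\xi|^2+(p^\perp\cdot\xi)^2\big)^{-1/2}.
$$
Thus $\nabla\psi_\lambda\equiv\sum c_\ell(p)\mathsf R_\ell h_\lambda\equiv\sum a_\ell\mathsf R_\ell h_\lambda$, which proves the claim.

*Step 2: absorption.* For $s>0$, the embedding $H^{s+1}\subset B^s_\infty$ and the product and composition estimates give
$$
\|b(p)g\|_{B^s_q}\lessapprox\|g\|_{B^s_q}+\|\eta\|_{H^{s+2}}\|g\|_q .\tag{3.7}
$$
For $s=0$ and $q=2$ this is trivial. By Step 1 and Lemma 2,
$$
\|\lambda^{1+s}r_\lambda\|_{\ell^2L^{4/3}}\lessapprox\Xi:=X\|f\|_{H^s}+X_s .
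$$
From (3.5), $h=u-\psi$ and Bernstein's inequality,
$$
\|f_\lambda\|_q\lessapprox\|u_\lambda\|_q+\lambda^{-1}\|f_\lambda\|_q+\lambda^{3/2-2/q}\|r_\lambda\|_{4/3}\qquad(q=2,4).\tag{3.8}
$$
Use this with $q=2$ for $\lambda>\Lambda$, and use $\|f\|_2\lessapprox1$ for $\lambda\le\Lambda$. This yields
$$
\Xi\le C_\epsilon X^\epsilon\big(X_s+X\Lambda^s+\Lambda^{-1/2}X\,\Xi\big).
$$
Choosing $\Lambda=(2C_\epsilon X^{1+\epsilon})^2$ absorbs the last term, so $\Xi\lessapprox X_s+X^{1+2s}$.

Splitting at a frequency $\mu\ge1$ gives $X\lesssim\mu^{1/2}+\mu^{-s}X_s$. Optimizing in $\mu$ gives $X^{1+2s}\lesssim X_s$. Hence $\Xi\lessapprox X_s$.

*Step 3: the term $N$.* Now (3.8) with $q=4$, together with $\lambda^{-1}\|f_\lambda\|_4\lesssim\|f_\lambda\|_2$, gives $\|f\|_{B^s_4}\lessapprox X_s$. Since $X_0\lesssim X$, it follows that $\|f\|_4\lessapprox X$.

The function $N$ is a quadratic form in $f$ whose coefficients are tempered in $p$. Thus $\|N\|_{4/3}\lessapprox X$. This suffices for $s=0$, because $L^{4/3}\subset B^0_{4/3}$. For $s>0$, (3.7) gives
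$$
\|N\|_{B^s_{4/3}}\lessapprox\|f\|_2\|f\|_{B_4^s}+\|\eta\|_{H^{s+2}}\|f\|_2\|f\|_4\lessapprox X_s.\qquad∎
$$

### 3.3 Differences

For two pairs $U,\tilde U$, let $\delta$ denote the difference of corresponding quantities. In this setting put $X=X(U)+X(\tilde U)$ and
$$
d_0=\|\delta U\|_{\mathcal H^0},\qquad d_1=\|\delta U\|_{\mathcal W},\qquad d_2=Xd_1+X^2(d_0d_1)^{1/2}.
$$

**Proposition 4.** *If $U,\tilde U$ are smooth, with $\mathcal H^0$ norms at most $M$, then*
$$
X\|\delta f\|_2+\|\lambda\,\delta r_\lambda\|_{\ell^2L^{4/3}}+\|\delta N\|_{4/3}\lessapprox d_2 .
$$

*Proof.* At a point of the segment joining the two pairs, let a dot denote the derivative in the direction $\dot U=\delta U/d_1$. Then
$$
\|\dot p\|_\infty\lesssim\sum_\mu\min(d_0/d_1,\mu^{-1/2})\lesssim(d_0/d_1)^{1/2}\le1 .
$$

Differentiate (3.6). If the derivative falls on $f$, we get the same expression with $\dot f$ in place of $f$. Otherwise we get an expression of the form (3.6) for the $\mathbb R^2$-valued function $(\eta,\dot\eta)$. Indeed, $\nabla b(p)\cdot\dot p$ is tempered in $(p,\dot p)$. Also $\partial_zk(y,z)\dot z$ is odd and homogeneous of degree $-2$ in $(y,z,\dot z)$. Lemma 2 with $s=0$ therefore gives
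$$
\|\lambda\dot r_\lambda\|_{\ell^2L^{4/3}}\lessapprox X(1+\|\dot f\|_2).\tag{3.9}
$$
The same bound holds for $\|\dot N\|_{4/3}$, since $|\dot N|\lessapprox|f||\dot f|+|f|^2$.

Differentiating (3.5) gives
$$
\|\dot f_\lambda\|_2\lessapprox\|\dot u_\lambda\|_2+\|h_\lambda\|_2+\lambda^{-1}\|\dot f_\lambda\|_2+\lambda^{1/2}\|\dot r_\lambda\|_{4/3}.
$$
We use this for $\lambda>\Lambda$. For lower frequencies, write $\dot h=\dot u-\dot\psi$ and $\dot\psi=R(\eta)\dot u+DR(\eta)[\dot\eta]u$. By Lemma 1(a), the first term of $\dot\psi$ is $\lessapprox1$ in $H^1$. By Lemma 1(c), the second is $\lessapprox\|\dot p\|_\infty$ in $H^{1/2}$. Altogether,
$$
\|\dot f\|_2\le C_\epsilon X^\epsilon\Big(1+\Lambda^{1/2}\|\dot p\|_\infty+\Lambda^{-1/2}X(1+\|\dot f\|_2)\Big).
$$
With $\Lambda=(2C_\epsilon X^{1+\epsilon})^2$ we get $\|\dot f\|_2\lessapprox1+X\|\dot p\|_\infty$. Insert this in (3.9) and integrate along the segment. ∎

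By density, $f$, $r_\lambda$ and $N$ extend continuously to $U\in\mathcal W$, and their defining formulas still hold. Proposition 4 and the case $s=0$ of Proposition 3 remain valid there.

## 4. Reduction to Schrödinger equations

We treat (1.2) together with a regularization. Let $J=1$ or $J=S_n$, and consider
$$
\eta_t=u-J\psi,\qquad u_t=-(1+\Delta^2)\eta-JN.\tag{4.1}
$$
Here $p,\psi,h,f,N,a_\ell,r_\lambda$ are computed from the pair $(J\eta,Ju)$. The quantities $X,X_s$ are computed from $U$, and dominate those of $JU$ up to a constant. All constants will be independent of $J$.

Assume that $U\in C\mathcal H^0\cap L^4\mathcal W$ solves (4.1) on $[0,T]$, with $T\le1$, and that
$$
\|\eta\|_{H^2}+\|\eta_t\|_2+\|u^\sharp\|_2+\|h\|_2\le M.\tag{4.2}
$$
We consider frequencies $\lambda\ge\lambda_0$, where $\lambda_0$ is large and depends only on $M$.

For $\ell\ge1$ the coefficients satisfy
$$
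\|a_\ell\|_\infty\lesssim\ell^{-20}\lambda^{1/2},\tag{4.3}
$$
$$
\|a_\ell\|_\infty+\|\nabla a_\ell\|_2+\lambda^{-1}\|\partial_ta_\ell\|_2\lessapprox\ell^{-20}.\tag{4.4}
$$
For (4.3), use Bernstein's inequality from $L^4$, (3.4), and $H^1\subset L^q$ for $2\le q<\infty$. In (4.4) only the time derivative needs comment. Write
$$
\partial_tc_\ell(p)=\operatorname{div}\big((\nabla c_\ell)(p)\,J\eta_t\big)-J\eta_t\,\operatorname{div}\big((\nabla c_\ell)(p)\big).
$$
For rough solutions this identity follows by mollification. The first term is the divergence of an $L^2$ function, and the second is in $L^1$. After applying $S_{\lambda/100}$, each costs one factor $\lambda$ in $L^2$.

Now take $J=1$ and two solutions with $\mathcal H^0$ norms at most $M$. Lemma 1(b) gives $\|\delta\eta_t\|_2\lesssim d_0$, and $\|\delta p\|_\infty\lesssim d_1$. The same formulas show that $\delta a_\ell$ satisfies (4.3) with an extra factor $d_0$, and (4.4) with an extra factor $d_1$.

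Choose real, even, smooth symbols $\pi_1,\pi_2$, homogeneous of degree zero, such that $\pi_1+\pi_2=1$ and $|\xi_j|\ge|\xi|/2$ on the support of $\pi_j$. Let $P_{\lambda,j}=\pi_j(D)P_\lambda$. Define
$$
m_\ell=|D|J^2Y_\ell(D/|D|)P_\lambda^+,\qquad \mathcal A=\frac12\sum_{\ell\ge0}(a_\ell m_\ell+m_\ell a_\ell),\qquad \mathcal Q=\frac12\mathcal A(-\Delta)^{-1}P^+_\lambda .
$$
The operator $\mathcal A$ is symmetric and preserves real functions. The kernel $\check m_\ell$ of $m_\ell$ satisfies
$$
\int(1+\lambda|y|)|\check m_\ell(y)|\,dy\lesssim\lambda(1+\ell)^4.\tag{4.5}
$$
Our symmetrized unknown is
$$
Z=Z_{\lambda,j}=w'+i(1-\mathcal Q)u',\qquad w'=-\Delta P_{\lambda,j}\eta,\quad u'=P_{\lambda,j}u .
$$
Its spectrum lies in $\Sigma=\{|\xi_j|\ge\lambda/5,\ |\xi|\le3\lambda\}$. By (4.3), $\mathcal Q$ has norm $O(\lambda^{-1/2})$ on $L^q$. For large $\lambda_0$ we therefore have
$$
\|Z\|_q\simeq\|w'\|_q+\|u'\|_q\qquad(q=2,4).\tag{4.6}
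$$
Let $\mathbb Y=L^2+L^{4/3}$. From now on, $\ell^2$ sums run over $\lambda\ge\lambda_0$ and $j=1,2$.

**Lemma 5.** *We have $Z_t=i(\Delta+\frac12\mathcal A)Z+F$, where*
$$
\|\lambda^sF\|_{\ell^2\mathbb Y}\lessapprox X_s
$$
*at almost every time. This holds for $s=0$, and for all $s\ge0$ if $U$ is smooth. For two solutions as above, $\|\delta F\|_{\ell^2\mathbb Y}\lessapprox d_2$.*

*Proof.* Apply $\mathsf D=\pi_j(D)JP_\lambda^+\operatorname{div}$ to (3.5). We have $h=Ju-\psi$ and $\mathsf D\mathsf R_\ell Ju_\lambda=-m_\ell u'$. Hence
$$
w'_t=-\Delta u'-\mathcal Au'+F_1,\qquad u'_t=\Delta w'+F_2,
$$
where $F_2=-P_{\lambda,j}(\eta+JN)$ and
$$
F_1=\mathsf Dr_\lambda+\sum_\ell\Big([\mathsf D,a_\ell]\mathsf R_\ell Ju_\lambda-\mathsf D(a_\ell\mathsf R_\ell\psi_\lambda)+\tfrac12[m_\ell,a_\ell]u'\Big).
$$
Since $\mathcal Q\Delta=-\frac12\mathcal A$ on $u'$ and $w'$, a direct calculation gives
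$$
F=F_1+i(1-\mathcal Q)F_2-i\mathcal Q_tu'-[\Delta,\mathcal Q]u'-\tfrac12\mathcal A\mathcal Qu'.
$$
By (4.4), (4.5) and Hölder's inequality, all the commutators and the term $\mathcal Q_tu'$ are $\lessapprox\|u_\lambda\|_4$ in $L^{4/3}$. The terms with $\psi_\lambda$ and $\mathcal{AQ}u'$ are $\lessapprox\|f_\lambda\|_2+\|u_\lambda\|_2$ in $L^2$. Thus
$$
\|F\|_{\mathbb Y}\lessapprox\lambda\|r_\lambda\|_{4/3}+\|N_\lambda\|_{4/3}+\|f_\lambda\|_2+\|\eta_\lambda\|_2+\|u_\lambda\|_{L^2\cap L^4}.\tag{4.7}
$$
Proposition 3 now gives the first estimate.

Each term of $F$ is linear in one of $r_\lambda,N,f,\eta,u$, and multilinear in the $a_\ell$. So $\|\delta F\|_{\mathbb Y}$ is bounded by the right side of (4.7) evaluated on differences, plus $d_1$ times the right side of (4.7) for one of the solutions. Propositions 3 and 4 give the second estimate. ∎

## 5. Linear estimates

Fix $\lambda\ge\lambda_0$ and $j$, and let $W(t)=e^{it(\Delta+m_0/2)}$. Space-time norms are taken over $[0,T]\times\mathbb R^2$.

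**Lemma 6.** *If $g$ has spectrum in $\Sigma$, then for $k=1,2$,*
$$
\|Wg\|_{L^4_{t,x}}+\lambda^{1/2}\|Wg\|_{L_j^\infty L^2}+(\lambda\log\lambda)^{-1/2}\|Wg\|_{L^2_kL^\infty}\lesssim\|g\|_2 .
$$

*Proof.* The dispersion relation $\varpi(\xi)=|\xi|^2-m_0(\xi)/2$ satisfies $\lambda^{-2}\varpi(\lambda\xi)=|\xi|^2+O(\lambda^{-1})$, together with all derivatives. Let $\mathcal K_t$ be the kernel of $W(t)S_{3\lambda}^2$. Stationary phase gives $|\mathcal K_t|\lesssim\min(\lambda^2,|t|^{-1})$. The $L^4$ bound follows by the $TT^*$ argument.

For $|x|\ge20\lambda|t|$, integration by parts gives $|\mathcal K_t(x)|\lesssim\lambda^2(1+\lambda|x|)^{-2}$. Combining the two kernel bounds,
$$
\sup_{|t|\le1,\,x_{3-k}}|\mathcal K_t(x)|\lesssim\frac{\lambda^2\,1_{|x_k|\le20\lambda}}{1+\lambda|x_k|}+\frac{\lambda^2}{(1+\lambda|x_k|)^2}.
$$
The right side has integral $O(\lambda\log\lambda)$ in $x_k$. So $TT^*$ also gives the third bound.

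Finally, $|\partial_j\varpi|\gtrsim\lambda$ on each of the two components of $\Sigma$. Changing variables from $\xi_j$ to $\varpi$ and applying Plancherel's theorem gives the second bound. ∎

For $Z\in C([0,T];L^2)$ with spectrum in $\Sigma$, put $\mathsf z(t)=W(-t)Z(t)$ and
$$
|||Z|||=\|Z\|_{L^\infty_tL^2_x}+\sup_{t_0<t_1<\cdots}\Big(\sum_i\|\mathsf z(t_{i+1})-\mathsf z(t_i)\|_2^2\Big)^{1/2}+\lambda^{1/2}\|Z\|_{L_j^\infty L^2}.
$$
Then
$$
\|Z\|_{L^4_{t,x}}\lesssim|||Z|||.\tag{5.1}
$$
Indeed, if $|||Z|||=1$, stopping times write $\mathsf z=\sum_{k\ge0}\mathsf z_k$, where $\mathsf z_k$ is a step function with $O(4^k)$ steps, each of norm $O(2^{-k})$ [KoT, HHK]. By Lemma 6, $\mathsf z_k$ contributes $O(2^{-k}4^{k/4})$, which is summable.

**Lemma 7.** *Let $\mathcal A$ be as in Section 4, and suppose that*
$$
\sum_{\ell\ge1}\ell^4\|a_\ell\|_{L^1_jL^\infty}\le\mathfrak m,\qquad \sum_{\ell\ge1}\ell^4\|\nabla a_\ell\|_{L^2_{t,x}}\le\gamma,
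$$
*where $\gamma$ is sufficiently small in terms of $M$ and $\mathfrak m$. Let $Z$ be absolutely continuous in $L^2$, with spectrum in $\Sigma$, and let $Z_t=i(\Delta+\frac12\mathcal A)Z+F+F'$. Then*
$$
|||Z|||\le C_{M,\mathfrak m}\,\mathcal N,\qquad \mathcal N=\|Z(0)\|_2+\|F\|_{L^{4/3}_t\mathbb Y}+\lambda^{-1/2}\|F'\|_{L^1_jL^2}.
$$

The constant $\mathfrak m$ need not be small. This is what allows large data.

*Proof.* The norm $|||Z|||$ is finite, by absolute continuity and Bernstein's inequality. Put $\Theta=\|Z\|_{L_j^\infty L^2}$. Since $\mathcal A$ is symmetric, (5.1) gives
$$
\|Z\|_{L^\infty_tL^2_x}^2\lesssim\mathcal N\,|||Z|||.\tag{5.2}
$$

Let $\varphi=\arctan(\epsilon_0\lambda(x_j-x^0))$, where $x^0\in\mathbb R$ and $\epsilon_0$ is a small absolute constant. Let $\mathcal M=-i\varphi\partial_j-\frac i2\varphi'$. Then
$$
\begin{aligned}
\frac d{dt}\langle\mathcal MZ,Z\rangle={}&\int\Big(2\varphi'|\partial_jZ|^2-\tfrac12\varphi'''|Z|^2\Big)dx\\
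&+\tfrac12\langle i[\mathcal M,\mathcal A]Z,Z\rangle+2\operatorname{Re}\langle F+F',\mathcal MZ\rangle .
\end{aligned}\tag{5.3}
$$
Integrate in time. By (5.1) and (5.2), the endpoint terms and the source terms are $\lesssim\lambda\mathcal N|||Z|||$.

The commutator has two kinds of terms. Those containing $[\mathcal M,a_\ell]=-i\varphi\,\partial_ja_\ell$ contribute $\lesssim\lambda\gamma\|Z\|_{L^4_{t,x}}^2$. For those containing $[\mathcal M,m_\ell]$, note that (4.5) gives, for any function $b=b(x_j)$,
$$
\|[b,m_\ell]g\|_{L^1_jL^2}\lesssim(1+\ell)^4\|\partial_jb\|_{L^1(\mathbb R)}\|g\|_{L_j^\infty L^2}.
$$
Apply this with $b=\varphi$ and $b=\varphi'$, and use (4.3). These terms contribute $\lesssim\lambda^{3/2}\Theta^2$.

For the main term, use the translation-invariant norm $\|g\|_*^2=\sup_{x^0}\iint\varphi'|g|^2\,dx\,dt$. Since $Z$ has spectrum in $\Sigma$, we have $\lambda\|Z\|_*\le C\|\partial_jZ\|_*$, with $C$ independent of $\epsilon_0$. Also $|\varphi'''|\le6\epsilon_0^2\lambda^2\varphi'$. So for small $\epsilon_0$, the $\varphi'''$ term is absorbed after taking the supremum over $x^0$.

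Moreover, $Z$ is reproduced by convolution in $x_j$ with a Schwartz kernel of width $1/\lambda$. Hence $\Theta\lesssim\|Z\|_*$, and (5.3) yields
$$
\lambda^2\Theta^2\lesssim\lambda\mathcal N|||Z|||+\lambda\gamma|||Z|||^2+\lambda^{3/2}\Theta^2 .
$$
For $\lambda\ge\lambda_0(M)$ it follows that
$$
\lambda\Theta^2\lesssim\mathcal N|||Z|||+\gamma|||Z|||^2.\tag{5.4}
$$

Now treat $\frac i2(\mathcal A-m_0)Z$ as a source term. Its $L^1_jL^2$ norm is $\lesssim\mathfrak m\lambda\Theta$. By duality, the first two bounds of Lemma 6 control each increment of $\mathsf z$ by the source norms on the corresponding time interval. For both source norms, the squares over a partition sum to at most the square of the full norm. For $L^{4/3}_t\mathbb Y$ this holds because $4/3\le2$, and for $L^1_jL^2$ it is Minkowski's inequality. Hence
$$
|||Z|||\lesssim\mathcal N+(1+\mathfrak m)\lambda^{1/2}\Theta .
$$
Combining this with (5.4) proves the lemma for small $\gamma$. ∎

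**Lemma 8.** *Suppose $\zeta(0)\in H^2$ and $\|\zeta_t\|_{L^\infty_tL^2_x}\le\beta$. Suppose that for all $\lambda\ge\lambda_0$ and $j=1,2$ we have $-\Delta P_{\lambda,j}\zeta=\operatorname{Re}Z_{\lambda,j}$, with $|||Z_{\lambda,j}|||\le\beta$. Then for all $\lambda\ge1$ and $k=1,2$,*
$$
\|\nabla\zeta_\lambda\|_{L^2_kL^\infty}\lesssim\lambda^{-1/8}\big(\|\zeta(0)\|_{H^2}+T^{1/14}\beta\big).
$$

*Proof.* Bernstein's inequality in one variable and integration in time give
$$
\|\nabla\zeta_\lambda\|_{L^2_kL^\infty}\lesssim\lambda^{-1/2}\|\zeta(0)\|_{H^2}+T\lambda^{3/2}\beta.\tag{5.5}
$$
This suffices for $\lambda<\lambda_0$.

For $\lambda\ge\lambda_0$ we use the Rademacher–Menshov argument on the grid $t_i=iT\lambda^{-4}$. Each $\mathsf z(t_i)-\mathsf z(0)$ is a sum of increments $\mathsf z_I$ over dyadic subintervals $I$ of $[0,T]$. There is at most one interval from each of $O(\log\lambda)$ generations. Thus, pointwise in $x$,
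$$
\max_i|Z(t_i)|\le\sup_t|W(t)\mathsf z(0)|+\sum_{\text{generations}}\Big(\sum_I\sup_t|W(t)\mathsf z_I|^2\Big)^{1/2}.
$$
By Lemma 6, the right side has $L^2_kL^\infty$ norm $\lesssim\lambda^{1/2}(\log\lambda)^{3/2}\beta$. Recovering $\nabla\zeta_\lambda$ from the $Z_{\lambda,j}$ gains a factor $\lambda^{-1}$. So the grid values contribute $\lesssim\lambda^{-1/4}\beta$.

As in (5.5), the oscillation of $\nabla\zeta_\lambda$ on one grid interval has norm $\lesssim\lambda^{-4}\lambda^{3/2}\beta$. Summing squares over the $\lambda^4$ intervals gives $\lambda^{-1/2}\beta$. Therefore $\|\nabla\zeta_\lambda\|_{L^2_kL^\infty}\lesssim\lambda^{-1/4}\beta$.

Combine this with (5.5), using $\min(T\lambda^{3/2},\lambda^{-1/4})\le T^{1/14}\lambda^{-1/8}$. ∎

## 6. Proof of the theorem

The system is invariant under $(\eta,u)(t)\mapsto(\eta,-u)(-t)$, so we consider $t\ge0$.

### 6.1 Uniform bounds for the regularized system

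Let $U_0$ be smooth. Take $J=S_n$ and initial data $S_nU_0$. Then (4.1) is a smooth ODE on the pairs in $\mathcal H^0$ with spectrum in $|\xi|\le2n$. By (2.2), it conserves
$$
\begin{aligned}
2E_n&=\|\eta\|_2^2+\|\Delta\eta\|_2^2+\|u\|_2^2-\langle Ju,\psi\rangle\\
&=\|\eta\|_2^2+\|\Delta\eta\|_2^2+\langle(1-J^2)u,u\rangle+\|h\|_2^2+\langle\psi,h\rangle .
\end{aligned}
$$
The first line shows that $E_n\le C\|U_0\|_{\mathcal H^0}^2$. Every term in the second line is nonnegative. We also have
$$
u=(1-J)u+h+\psi,\qquad \eta_t=(1-J^2)u+Jh .
$$
With Lemma 1(d), this gives (4.2) at all times, with $M$ depending only on a bound for $\|U_0\|_{\mathcal H^0}$. Lemma 1(a) gives $\|S_1u_t\|_2\lesssim\|\eta\|_2+\|N\|_1\lesssim1$. Hence the ODE solution is global, and $\|S_1u(t)\|_2\lesssim1+t$.

On $[0,T]$ define
$$
\mathcal S_s(T)=1+\big\|\lambda^s|||Z_{\lambda,j}|||\big\|_{\ell^2},\qquad I_s=1+\|\eta(0)\|_{H^{s+2}}+\|u^\sharp(0)\|_{H^s}.
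$$
Only finitely many $Z_{\lambda,j}$ are nonzero, and they are $C^1$ in time. So $\mathcal S_s$ is continuous in $T$. By (4.2), (4.6), (5.1) and Minkowski's inequality,
$$
\sup_t\big(\|\eta\|_{H^{s+2}}+\|u^\sharp\|_{H^s}\big)\lesssim\mathcal S_s,\qquad \|X\|_{L^4_t}\lesssim\mathcal S_0,\qquad \|X_s\|_{L^4_t}\lesssim\mathcal S_0\mathcal S_s .
$$

Make the bootstrap assumption
$$
T^{1/14}\mathcal S_0(T)\le1.\tag{6.1}
$$
Lemma 8 gives $\|\nabla\eta_\lambda\|_{L^2_jL^\infty}\lesssim\lambda^{-1/8}$, and (4.2) gives $\|\nabla\eta_\lambda\|_{L^\infty_{t,x}}\lesssim1$. Interpolating and summing over $\lambda$,
$$
\|\nabla\eta\|_{L^q_jL^\infty}\le C_{M,q}\qquad(2\le q<\infty).\tag{6.2}
$$
By the quadratic vanishing in (3.4), we may take $\mathfrak m\lesssim1$ in Lemma 7. By (4.4) and (6.1), we may take
$$
\gamma\lesssim\|X^{1/2}\|_{L^2_t}\lesssim T^{3/8}\mathcal S_0^{1/2}\le T^{1/4}.
$$
By Lemma 5 and Minkowski's inequality,
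$$
\|\lambda^sF\|_{\ell^2L^{4/3}_t\mathbb Y}\lesssim\|X^{1/2}X_s\|_{L^{4/3}_t}\lesssim T^{3/8}\mathcal S_0^{3/2}\mathcal S_s\le T^{1/4}\mathcal S_s .
$$
For small $T$, Lemma 7 therefore gives
$$
\mathcal S_s\le C_{M,s}\big(I_s+T^{1/4}\mathcal S_s\big).\tag{6.3}
$$

Take $s=0$, and recall that $I_0\le1+M$. For $T\le T_0(M)$, (6.3) gives $\mathcal S_0\le C_M$, which strictly improves (6.1). By continuity, (6.1) holds up to $T_0(M)$. For general $s$, (6.3) then gives $\mathcal S_s\lesssim I_s$ on an interval of length $T_s(M)$.

Since (4.2) holds at all times, we can iterate with fixed time steps. This proves (1.4) uniformly in $n$. It also bounds all the norms in (1.3), in terms of $I$, $q$ and a bound for $\|U_0\|_{\mathcal H^0}$ only.

### 6.2 Smooth solutions

By Section 6.1 and Proposition 3, the regularized solutions, their time derivatives and their potentials $\psi_n$ are bounded in every Sobolev space on bounded time intervals. A subsequence of the solutions converges locally uniformly, with all spatial derivatives, to a limit $U$.

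At each time we pass to the weak limit in (2.1), using compactly supported test functions, which are dense. Uniqueness in (2.1) shows that $\psi_n$ converges to $R(\eta)u$, and the convergence is locally smooth. Hence $U$ solves (1.2). It inherits the bounds of Section 6.1. The equation makes it smooth in time, and (2.2) shows that it conserves $E$. Defining $\mathsf P$ by Bernoulli's law gives a smooth solution of (1.1).

### 6.3 Stability and uniqueness

**Proposition 9.** *Let $U,\tilde U$ be solutions on $I=[0,T_*]$. Suppose that their norms in (1.3), for $q\le2q_0$, are at most $M$. Then*
$$
\|\delta U\|_{C(I;\mathcal H^0)\cap L^4(I;\mathcal W)}\le C_{M,T_*}\|\delta U(0)\|_{\mathcal H^0}.
$$

*Proof.* It suffices to work on an interval $[0,T]$ with $T$ small in terms of $M$, and then iterate. After enlarging $M$, Section 4 applies with $J=1$. By (3.4) and (4.4), both solutions satisfy the hypotheses of Lemma 7, with $\mathfrak m\lesssim1$ and $\gamma\lesssim T^{3/8}$. Each $Z_{\lambda,j}$ is absolutely continuous in $L^2$, by its equation and its bounded spectrum. Lemmas 5 and 7 give
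$$
\big\|\,|||Z|||\,\big\|_{\ell^2}+\big\|\,|||\tilde Z|||\,\big\|_{\ell^2}\lesssim1.\tag{6.4}
$$
So the following quantities are finite:
$$
\mathcal D_1=\big\|\,|||\delta Z|||\,\big\|_{\ell^2},\qquad \mathcal D=\mathcal D_1+\sup_td_0 .
$$

We have
$$
\delta Z=\delta w'+i(1-\mathcal Q)\delta u'-i(\delta\mathcal Q)\tilde u',\qquad \|\delta\mathcal Q\|_{L^q\to L^q}\lesssim\lambda^{-1/2}d_0 .
$$
It follows that
$$
\|\delta Z(0)\|_{\ell^2L^2}\lesssim d_0(0),\qquad \|d_1\|_{L^4_t}\lesssim\mathcal D,\qquad d_0\lesssim\|S_{\lambda_0}\delta U\|_{\mathcal H^0}+\mathcal D_1.\tag{6.5}
$$
In the last bound we absorbed a term $C\lambda_0^{-1/2}d_0$, by taking $\lambda_0$ large.

Recall that $X^{1/4}d_2=X^{5/4}d_1+X^{9/4}(d_0d_1)^{1/2}$. By Hölder's inequality, these two terms are $O(\mathcal D)$ in $L_t^{16/9}$ and $L_t^{16/11}$ respectively. Proposition 4 and Lemma 5 therefore give
$$
\|\delta N\|_{L^{4/3}_{t,x}}+\|\delta F\|_{\ell^2L_t^{4/3}\mathbb Y}\lesssim\|X^{1/4}d_2\|_{L_t^{4/3}}\lesssim T^{1/16}\mathcal D.\tag{6.6}
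$$
Integrating the low-frequency part of (1.2), we obtain
$$
\sup_t\|S_{\lambda_0}\delta U\|_{\mathcal H^0}\lesssim d_0(0)+T^{1/16}\mathcal D.\tag{6.7}
$$

At high frequencies,
$$
\delta Z_t=i(\Delta+\tfrac12\mathcal A)\delta Z+\delta F+F',\qquad F'=\tfrac i2(\delta\mathcal A)\tilde Z .
$$
Apply Lemma 8 to $\zeta=\delta\eta$, with $\beta\lesssim\mathcal D$. Together with (3.4) and the Cauchy–Schwarz inequality in $x_j$, it gives
$$
\ell^{20}\|\delta a_\ell\|_{L^1_jL^\infty}\lesssim\|\delta p\|_{L^2_jL^\infty}\lesssim d_0(0)+T^{1/14}\mathcal D .
$$
By (4.5) and (6.4), the same bound holds for $\|\lambda^{-1/2}F'\|_{\ell^2L^1_jL^2}$. Lemma 7 and (6.5)–(6.7) now yield
$$
\mathcal D\lesssim d_0(0)+T^{1/16}\mathcal D .
$$
For small $T$ this gives $\mathcal D\lesssim d_0(0)$, as required. ∎

In particular, solutions are unique.

### 6.4 General data

Let $U_0\in\mathcal H^s$, and let $U^\mu$ be the smooth solution with data $S_\mu U_0$. The norms of $U^\mu$ in (1.3) are bounded uniformly in $\mu$. By Proposition 9, $U^\mu$ converges in $C(I;\mathcal H^0)\cap L^4(I;\mathcal W)$ to a limit $U$.

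The nonlinear terms converge by Lemma 1(b) and Proposition 4, as in (6.6). The remaining bounds in (1.3), and the bound (1.4), pass to the limit by lower semicontinuity. So $U$ is a solution. It conserves $E$, because $E$ is continuous on $\mathcal H^0$. Proposition 9 gives the Lipschitz dependence for $s=0$.

For $s>0$, write $U=U^\lambda+(U-U^\lambda)$. Apply (1.4) at level $s+1$ to the first term and Proposition 9 to the second. This gives
$$
\|P_\lambda U\|_{C(I;\mathcal H^s)}\lesssim\lambda^{-1}\big(1+\|S_\lambda U_0\|_{\mathcal H^{s+1}}\big)+\lambda^s\|(1-S_\lambda)U_0\|_{\mathcal H^0}.
$$
By Young's inequality, the right side is an $\ell^2$ sequence that depends continuously on $U_0\in\mathcal H^s$. The high-frequency tails of $U$ are therefore small, uniformly in $t\in I$ and along any convergent sequence of data. Together with the case $s=0$, this proves $U\in C(I;\mathcal H^s)$ and the continuity of the flow.

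Finally, let $U\in C(I;\mathcal H^2)$ be any distributional solution. Then $U\in L^\infty(I;\mathcal W)$ and $\nabla\eta$ is bounded. Proposition 3 with $s=1$, applied to smooth approximations at each time, gives $\psi\in L^\infty(I;H^2)$. Hence $\nabla\eta_t\in L^\infty(I;H^1)$. Since $H^1\subset L^2_{x_j}L^\infty_{x_{3-j}}$, integration in time gives $\nabla\eta\in L^2_jL^\infty$. So (1.3) holds automatically, which proves part 3. ∎

## References

- [AA] S. Agrawal, T. Alazard, *Refined Rellich boundary inequalities for the derivatives of a harmonic function*, arXiv:2205.04756.
- [AGZ] D. Alonso-Orán, R. Granero-Belinchón, J. S. Ziebell, *Weakly nonlinear models for hydroelastic water waves*, arXiv:2603.27802.
- [AKT] T. Alazard, I. Kukavica, A. Tuffaha, *Global-in-time weak solutions for an inviscid free surface fluid-structure problem without damping*, arXiv:2404.09820.
- [AM] T. Alazard, G. Métivier, *Paralinearization of the Dirichlet to Neumann operator, and regularity of three-dimensional water waves*, Comm. Partial Differential Equations 34 (2009).
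- [ASY] T. Alazard, C. Shao, H. Yang, *Global well-posedness of a 2D fluid-structure interaction problem with free surface*, arXiv:2504.00213.
- [AyKT] M. S. Aydın, I. Kukavica, A. Tuffaha, *A free boundary inviscid model of flow-structure interaction*, arXiv:2501.12515.
- [BCD] H. Bahouri, J.-Y. Chemin, R. Danchin, *Fourier Analysis and Nonlinear Partial Differential Equations*, Springer, 2011.
- [BS] J. L. Bona, R. Smith, *The initial-value problem for the Korteweg–de Vries equation*, Philos. Trans. Roy. Soc. London A 278 (1975).
- [D] S. Doi, *On the Cauchy problem for Schrödinger type equations and the regularity of solutions*, J. Math. Kyoto Univ. 34 (1994).
- [HHK] M. Hadac, S. Herr, H. Koch, *Well-posedness and scattering for the KP-II equation in a critical space*, Ann. Inst. H. Poincaré Anal. Non Linéaire 26 (2009).
- [IK] A. D. Ionescu, C. E. Kenig, *Low-regularity Schrödinger maps, II*, Comm. Math. Phys. 271 (2007).
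- [IP] A. D. Ionescu, F. Pusateri, *Recent advances on the global regularity for irrotational water waves*, arXiv:1710.11483.
- [KoT] H. Koch, D. Tataru, *Dispersive estimates for principally normal pseudodifferential operators*, Comm. Pure Appl. Math. 58 (2005).
- [KPV] C. E. Kenig, G. Ponce, L. Vega, *Small solutions to nonlinear Schrödinger equations*, Ann. Inst. H. Poincaré Anal. Non Linéaire 10 (1993).
- [KT] I. Kukavica, A. Tuffaha, *A free boundary inviscid model of flow-structure interaction*, arXiv:2205.12103.
- [L] D. Lannes, *The Water Waves Problem*, American Mathematical Society, 2013.
- [WY] W. Wang, L. Yang, *Global well-posedness for a damped two-dimensional fluid-beam system*, arXiv:2610.18310.
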